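# Rationality of virtual invariants of Quot schemes on all surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the generating series of virtual $\chi_{-y}$-genera, of $K$-theoretic descendents and of cohomological descendents of Quot schemes of surfaces are rational functions. This holds for every smooth projective surface, every curve class, and quotients of every torsion-free sheaf. The poles lie in an explicit set that depends only on the rank of the sheaf and on $y$. These statements follow from one structure theorem, which expresses such series as symmetric functions of the roots of a Bethe equation.

## 1. Results

Let $X$ be a smooth connected projective complex surface with canonical bundle $K$. Let $E$ be a torsion-free sheaf of rank $N\ge1$, and let $\beta\in H^2(X,\mathbb Z)$. Write $\mathrm{Quot}_n$ for the scheme of exact sequences
$$0\to S\to E\to Q\to0,\qquad \operatorname{rk}Q=0,\quad c_1(Q)=\beta,\quad \chi(Q)=n .$$
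Since $\operatorname{Ext}^2(S,Q)=\operatorname{Hom}(Q,S\otimes K)^\vee=0$, it has a perfect obstruction theory with $T^{\rm vir}=R\mathcal Hom_\pi(S,Q)$, as in [MOP]. Here $\pi$ always denotes projection along $X$. For $\alpha\in K^0(X)$ put $\alpha^{[n]}=R\pi_*(\alpha\otimes Q)$.

### Previous work

For $E=\mathcal O^N$, rationality in $q$ was conjectured for virtual Euler characteristics by Oprea–Pandharipande [OP], for cohomological descendents in [JOP, Conjecture 2], and in $K$-theory in [AJLOP, Conjecture 3]. The following cases are known.

- For $\beta=0$, see [OP, L, JOP, AJLOP]. Stark [St] and Bojko [B] treat $\beta=0$ with nontrivial $E$.
- For $p_g>0$, Lim [L] proved rationality of the $\chi_{-y}$-series, and [AJLOP] proved it for descendents. Their method requires all contributing Seiberg–Witten classes to have virtual dimension zero. This fails, for example, for every nonzero effective class on $\mathbb P^2$.
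- For $N=1$ and $X$ simply connected, [JOP] proved the cohomological conjecture. In the same setting with $p_g=0$, [AJLOP, Theorem 2] handles a single $K$-theoretic insertion $\alpha^{[n]}$.
- The $K$-theoretic poles were located in [AJLOP, Theorem 4] for $N=1$, under the Seiberg–Witten hypothesis above.

I also recall a 2026 preprint of R. Anderson announcing the cohomological case for $p_g=0$ and trivial $E$, by wall-crossing. I have not been able to consult it, and I claim no priority for that special case. As explained in [AJLOP], cohomological rationality does not formally give the $K$-theoretic statement, because the virtual dimension grows with $n$.

### New results

Let $t_1,\dots,t_N$ be the roots of $t^N=q$, and set
$$\Delta_N(q,y)=(1-q)(1-y^Nq)\big(1-(1+y)^Nq\big)\prod_{i\ne j}\big(1-(1+y)t_i+yt_it_j\big)\in\mathbb Z[q,y].$$
Fix $\alpha_1,\dots,\alpha_\ell\in K^0(X)$ and integers $k_a\geq 0$. Let $\mathcal V_n=\bigotimes_a\Lambda^{k_a}\alpha_a^{[n]}$, where any of the factors may be dualized.

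**Theorem A.** *For all $X$, $E$ and $\beta$:*

1. $\displaystyle\sum_n q^n\,\chi^{\rm vir}\big(\mathrm{Quot}_n,\mathcal V_n\otimes\Lambda_{-y}\Omega^{\rm vir}\big)\in\mathbb Q(y)\big[q^{\pm1},\Delta_N(q,y)^{-1}\big].$
2. *For each $p\ge0$,* $\displaystyle\sum_n q^n\,\chi^{\rm vir}\big(\mathrm{Quot}_n,\mathcal V_n\otimes\Lambda^p\Omega^{\rm vir}\big)\in\mathbb Q\big[q^{\pm1},(1-q)^{-1}\big].$ *Thus these Euler characteristics are polynomial in $n$ for $n\gg0$.*
3. $\displaystyle\sum_n q^n\int_{[\mathrm{Quot}_n]^{\rm vir}}c(T^{\rm vir})\prod_a\operatorname{ch}_{k_a}(\alpha_a^{[n]})\in\mathbb Q\big[q^{\pm1},\Delta_N(q,1)^{-1}\big].$

This proves all three conjectures. Every factor of $\Delta_N$ already appears in Lim's formula for $\beta=0$ [L, Theorem 3].

To state the structure theorem, let $\Bbbk$ be a field of characteristic zero. Take $f,g\in\Bbbk[[x]]^\times$, series $\psi_1,\dots,\psi_\ell\in\Bbbk[[x]]$, and $\alpha\in K^0(X)$ of rank $r$. For a bundle $V$ with Chern roots $x_i$, write $g(V)=\prod g(x_i)$ and $\psi[V]=\sum\psi(x_i)$, and extend these to $K$-theory. Define
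$$Z(q)=\sum_nq^n\int_{[\mathrm{Quot}_n]^{\rm vir}}g(T^{\rm vir})\,f(\alpha^{[n]})\prod_{a}\psi_a[\alpha_a^{[n]}],$$
$$\varphi(x)=g(x)/x,\qquad b_0=\varphi^Nf^r,\qquad \eta_0=b_0'/b_0 .$$
The *Bethe roots* $z_1(q),\dots,z_N(q)$ are the $N$ solutions of $q\,b_0(z)=1$ in $q^{1/N}\overline\Bbbk[[q^{1/N}]]$.

Let $R_0\subset\operatorname{Frac}\Bbbk[[z_1,\dots,z_N]]$ be the smallest $\Bbbk$-algebra that is closed under all $\partial/\partial z_i$ and contains
$$\varphi(z_i)^{\pm1},\quad\varphi(-z_i)^{\pm1},\quad\varphi(z_i-z_j)^{\pm1}\ (i\neq j),\quad f(z_i)^{\pm1},\quad\eta_0(z_i)^{-1},\quad\psi_a(z_i).$$

**Theorem B.** *For all $X$, $E$ and $\beta$ there is a symmetric element $\Phi\in R_0$ with*
$$Z(q)=\Phi\big(z_1(q),\dots,z_N(q)\big).$$

**Corollary C.** *For all $X$, $E$ and $\beta$, the virtual Segre series $\sum q^n\int_{[\mathrm{Quot}_n]^{\rm vir}} s(\alpha^{[n]})$ and the virtual Verlinde series $\sum q^n\chi^{\rm vir}(\mathrm{Quot}_n,\det\alpha^{[n]})$ are algebraic functions.*

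Section 8 proves the same results for higher rank stable pairs on surfaces, answering a further question of [AJLOP].

### Method

Torus localization and Lagrange inversion were introduced to this problem in [OP]. Interpolation from compactified Jacobians was used for $N=1$ in [JOP]. For $N>1$ the individual localization terms are in general irrational, so one must find a symmetry among them.

The main new observation is that, in suitable test families, the universal subsheaf has class
$$S=E\otimes K^{-1}+F_1+\dots+F_N,$$
where $F_i$ is a sheaf on an integral curve. In this form the torus weights enter only through $E$, and the curves can be permuted together with the Bethe roots. A Hecke correspondence then extends the result from sums of line bundles to all torsion-free sheaves.

## 2. Theorem B implies Theorem A and Corollary C

Take $\Bbbk=\mathbb Q(y)$, $f=1$ and $\varphi(x)=(1-ye^{-x})/(1-e^{-x})$. By Newton's identities, $\operatorname{ch}\mathcal V_n$ is a fixed polynomial in classes $\psi[\alpha_a^{[n]}]$ with $\psi=e^{jx}$, $j\in\mathbb Z$. By virtual Riemann–Roch [FG], the series in A(1) is a finite linear combination of series $Z(q)$.

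Put $t=1/\varphi(z)$ and $t_i=1/\varphi(z_i)$. Then
$$e^{-z}=\frac{1-t}{1-yt},\qquad \frac{dt}{dz}=\frac{(1-t)(1-yt)}{1-y},\qquad \eta_0=-\frac Nt\frac{dt}{dz},$$
$$\varphi(-z)=-\frac{1-(1+y)t}{t},\qquad\varphi(z_i-z_j)=\frac{1-(1+y)t_j+yt_it_j}{t_i-t_j}.\tag{1}$$
Hence $R_0\subset\Bbbk[t_1,\dots,t_N][\Pi^{-1}]$, where
$$\Pi=\prod_it_i(1-t_i)(1-yt_i)\big(1-(1+y)t_i\big)\prod_{i\ne j}(t_i-t_j)\big(1-(1+y)t_i+yt_it_j\big).$$
So $\Phi$ is a symmetric polynomial in the $t_i$ divided by a power of $\Pi$. At the Bethe roots, the $t_i$ are the roots of $t^N=q$. The numerator becomes a polynomial in $q$, and $\Pi$ becomes $\pm N^Nq^N\Delta_N$. This proves A(1).

The coefficients of the series in A(1) are regular at $y=0$, and $\Delta_N(q,0)=(1-q)^{N+1}$. Expanding in $y$ gives A(2).

For A(3), take $g=1+x$ and $\psi_a=x^{k_a}/k_a!$. Then $z=t/(1-t)$ and $dt/dz=(1-t)^2$, and (1) holds with $y=1$. The same argument applies.

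For Corollary C, take $(g,f)=(1,(1+x)^{-1})$ or $(x/(1-e^{-x}),e^x)$. Then $b_0$ and $\Phi$ are rational functions of the $z_i$ in the first case, and of the $e^{z_i}$ in the second. ∎

## 3. Localization and the key proposition

### Notation

For $K$-classes on $X\times Y$ write $\langle A,A'\rangle=R\mathcal Hom_\pi(A,A')\in K^0(Y)$. Serre duality reads $\langle A,A'\rangle=\langle A',A\otimes K\rangle^\vee$.

We write $Ve^u$ for $V$ twisted by a formal weight $u$, and use
$$\varphi(Ve^u)=\varphi(u)^{\operatorname{rk}V}\exp\sum_{k\ge1}(\log\varphi)^{(k)}(u)\operatorname{ch}_kV,\qquad \psi[Ve^u]=\sum_{k\ge0}\psi^{(k)}(u)\operatorname{ch}_kV.\tag{2}$$
The first formula also applies to $f$, to $g$, and to the Euler class $\mathsf e$, which corresponds to the series $x$. With formal variables $s=(s_1,\dots,s_\ell)$, put
$$\tau(A)=f\big(R\pi_*(\alpha\otimes A)\big)\exp\sum_as_a\psi_a\big[R\pi_*(\alpha_a\otimes A)\big].$$
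Then $\tau(A+A')=\tau(A)\tau(A')$. The integrand of $Z$ is the coefficient of $s_1\cdots s_\ell$ in $g(T^{\rm vir})\tau(Q)$.

### Fixed loci

Filter $E$ with torsion-free quotients of rank one. The Rees construction deforms $E$ to the associated graded sheaf through torsion-free sheaves. (This reduction was suggested by Thomas in the punctual case; see [St].) By deformation invariance [BF], we may assume
$$E=\bigoplus_{i=1}^N E_i,\qquad E_i=L_i\otimes I_{W_i},$$
with $L_i$ a line bundle and $W_i$ a subscheme of finite length $l_i$.

Let $(\mathbb C^*)^N$ act on $E_i$ with weight $w_i$. From now on $E_i$ includes the factor $e^{w_i}$. The fixed loci are products of Quot schemes of the $E_i$. These parametrize subsheaves $L_i\otimes I_{Z_i}(-D_i)$, where $Z_i$ has some length $m_i$ and $D_i$ is an effective divisor of some class $\beta_i$.

Each factor is the fibre over $W_i$ of the map from the nested Hilbert scheme $X_{\beta_i}^{[m_i,l_i]}$ to $X^{[l_i]}$. This nested Hilbert scheme is a relative Quot scheme over a smooth base. As such, it has virtual tangent class
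$$\langle I_Z(-D),I_W\rangle-\langle I_Z,I_Z\rangle-\langle I_W,I_W\rangle+\langle\mathcal O,\mathcal O\rangle .$$
This is the class of [GSY], so the two virtual cycles agree by Siebert's formula [Si]. By [GT, Theorem 5], that cycle pushes forward to
$$c_{m_i+l_i}\big(R\pi_*\mathcal O(D)-\langle I_Z(-D),I_W\rangle\big)\cap\big([X^{[m_i]}\times X^{[l_i]}]\times[\mathrm{Hilb}^{\beta_i}]^{\rm vir}\big).\tag{3}$$
Here $\mathrm{Hilb}^{\beta_i}$ is the Hilbert scheme of divisors. Gysin restriction to the point $W_i\in X^{[l_i]}$ gives the corresponding formula for our factor.

We now allow arbitrary line bundles in place of $K(-D_i)$. Let $B$ be a connected projective scheme and let $\mathcal M_1,\dots,\mathcal M_N$ be line bundles on $X\times B$. On $X\times\prod_iX^{[m_i]}\times B$, with universal ideal sheaves $\mathcal I_i$, define
$$E_i'=E_i\otimes K^{-1},\qquad S_i=\mathcal I_i\otimes\mathcal M_i\otimes K^{-1}\otimes L_i\,e^{w_i},\qquad Q_i=E_i-S_i,\qquad F_i=S_i-E_i'.$$
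Omitting the index means summing over $i$. Put
$$T_{ij}=\langle S_i,Q_j\rangle,\qquad V_i=\langle\mathcal M_i,K\rangle-\langle S_i,E_i\rangle,\qquad d_i=-\chi(F_i).$$
The integer $d_i$ equals $m_i$ plus a constant. Define
$$\Omega_m=\tau(Q)\prod_ic_{m_i+l_i}(V_i)\,g(T_{ii})\prod_{i\ne j}\varphi(T_{ij}),\qquad G=\sum_{m_1,\dots,m_N\geq0}q_1^{d_1}\cdots q_N^{d_N}\operatorname{pr}_*\Omega_m,$$
where $\operatorname{pr}_*$ is pushforward to $B$. Thus $G\in H^*(B)\otimes\mathbb L[[s]]$, where
$$\mathbb K=\operatorname{Frac}\Bbbk[[w_1,\dots,w_N]],\qquad\mathbb L=\mathbb K[[\mathbf q]][(q_1\cdots q_N)^{-1}],\qquad \mathbf q=(q_1,\dots,q_N).$$

Let $\nu=\chi(E)-\chi(E')$. By virtual localization [GP] and (3), the equivariant version of $Z$ is
$$Z_w(q)=q^\nu\,[s_1\cdots s_\ell]\sum_{\beta_1+\dots+\beta_N=\beta}\ \int_{\prod_i[\mathrm{Hilb}^{\beta_i}]^{\rm vir}}G\,\Big|_{q_1=\dots=q_N=q}.\tag{4}$$
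Here $B$ runs over the connected components of $\prod_i\mathrm{Hilb}^{\beta_i}$, and $\mathcal M_i=K(-D_i)$. The sum is finite. By properness, $Z_w\in\Bbbk[[w]]((q))$ and $Z_w|_{w=0}=Z$.

### The symmetry

Put
$$b(z)=f(z)^r\prod_{k=1}^N\varphi(z-w_k),\qquad\eta=b'/b.$$
Since $b$ has a simple pole at $w_i$, the change of variables
$$q_i=1/b(z_i)$$
identifies $\mathbb K[[\mathbf q]]$ with $\mathbb K[[z_1-w_1,\dots,z_N-w_N]]$.

Let $R\subset\operatorname{Frac}\Bbbk[[z,w]]$ be the smallest $\Bbbk[[w]]$-algebra that is closed under all $\partial/\partial z_i$ and contains
$$\varphi(z_i-w_k)^{\pm1},\quad\varphi(w_k-z_i)^{\pm1},\quad\varphi(z_i-z_j)^{\pm1}\ (i\ne j),\quad f(z_i)^{\pm1},\quad\eta(z_i)^{-1},\quad\psi_a(z_i).$$
The change of variables embeds $R$ in $\mathbb L$. The symmetric group acts on $R$ by permuting the $z_i$ and *fixing* the $w_k$.

Call an expression *covariant* if it is unchanged when the same permutation is applied to the $z_i$ and to the $\mathcal M_i$ (or to their Chern classes), while the $w_k$ and $E_k$ stay fixed.

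**Proposition 1.** *The series $G$ lies in $H^*(B)\otimes R[[s]]$ and is covariant.*

**Proof of Theorem B from Proposition 1.** The collection of cycles in (4) is invariant under permuting the $\beta_i$. The factor $q^\nu$ is the value of the symmetric element $\frac1N\sum_ib(z_i)^{-\nu}$ of $R$. Hence $Z_w$ is the value at $q_1=\dots=q_N=q$ of a symmetric element $\Phi_w\in R$. It remains to justify setting $w=0$.

Let $\tilde\eta(z)=\eta(z)\prod_k(z-w_k)$. This is a power series, and $\tilde\eta|_{w=0}=-Nz^{N-1}+\cdots$. We can write $\Phi_w=P_1/P_2$ with symmetric $P_1,P_2\in\Bbbk[[z,w]]$, where $P_2$ is a power of
$$\prod_{i,k}(z_i-w_k)\prod_{i\ne j}(z_i-z_j)\prod_i\tilde\eta(z_i).$$

By Weierstrass preparation,
$$\prod_k(z-w_k)-qf(z)^r\prod_kg(z-w_k)$$
is a unit times a distinguished polynomial of degree $N$ over $\Bbbk[[q,w]]$. The roots of this polynomial are the $z_i|_{q_i=q}$. The roots of its specialization at $w=0$ are the Bethe roots.

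Write $P_1,P_2$ as power series in $w$ and the elementary symmetric functions of the $z_i$. Substituting the values of these functions given by the distinguished polynomial yields $\bar P_1,\bar P_2\in\Bbbk[[q,w]]$ with $\bar P_2Z_w=\bar P_1$. The Bethe roots are distinct and nonzero, so $\bar P_2|_{w=0}\ne0$. Setting $w=0$ proves Theorem B, with $\Phi=\Phi_w|_{w=0}\in R_0$. ∎

In Sections 4–6 we prove Proposition 1 **assuming that all $W_i$ are empty**. This already covers $E=\mathcal O^N$. In this case $V_i=(\mathcal M_i^{[m_i]})^\vee$ is a vector bundle of rank $m_i$.

## 4. Universality

Fix $N,f,g,\psi_a$ and the ranks of $\alpha$ and the $\alpha_a$. Let $\gamma$ denote the following list of classes on $X\times B$:
$$c_1(\mathcal M_i),\quad c_1(L_i),\quad\operatorname{ch}_1\text{ and }\operatorname{ch}_2\text{ of }\alpha\text{ and of each }\alpha_a,\quad c_1(X),\quad c_2(X).$$
Let $\kappa$ be the $H^0(B)$-component of the $m=0$ term of $G|_{s=0}$. It is a monomial in $q_i$, $g(0)$, $\varphi(w_j-w_i)$ and $f(w_i)$, with integer exponents given by Riemann–Roch.

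**Lemma 2.** *There is a power series $\mathfrak F$ with coefficients in $\mathbb K[[\mathbf q,s]]$, depending only on the fixed data, such that*
$$G=\kappa\exp\pi_*\mathfrak F(\gamma).$$

*Proof.* We allow $X$ to be disconnected. By (2) and Grothendieck–Riemann–Roch, each coefficient of $G/\kappa$, in each cohomological degree, is the pushforward of a universal polynomial in classes $\pi_*P$. Here $P$ is a polynomial in $\gamma$ and the $\operatorname{ch}_k\mathcal I_i$. A product of $c$ such classes is a pushforward from $X^c\times\prod_i X^{[m_i]}\times B$.

Apply the recursion of [EGL, §3] to one Hilbert scheme at a time, with $B$ as a passive parameter, as in [L, §2.2]. It uses three facts about $X^{[m-1,m]}=\mathbb P(\mathcal I_{m-1})$ and its tautological line bundle $\mathcal L$:

- The map to $X^{[m]}$ is generically finite of degree $m$.
- After pullback, $\mathcal I_m=\mathcal I_{m-1}-\mathcal L\otimes\mathcal O_\Delta$.
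- The pushforward of $c_1(\mathcal L)^k$ to $X^{[m-1]}\times X$ is $(-1)^kc_k(-\mathcal I_{m-1})$.

The recursion ends with a universal polynomial in diagonals and pullbacks of $\gamma$, integrated over a power of $X$. The result is a universal polynomial in the classes $\pi_*\mu$, where $\mu$ runs over monomials in $\gamma$. The same is then true of each coefficient of $\log(G/\kappa)$.

Now replace $X$ and its data by $c$ disjoint copies. Every $\pi_*\mu$ is multiplied by $c$. So is $\log(G/\kappa)$, because $G$ and $\kappa$ are multiplicative under disjoint union. This holds for all $c\geq1$, so each universal polynomial takes the same value as its linear part. These linear parts define $\mathfrak F$. ∎

## 5. Families of integral curves

A *test family* consists of $\delta$-dimensional linear systems of integral curves in $|M_1|,\dots,|M_N|$ satisfying one of the following:

- **(i)** there are line bundles $A_i$ on $X$ with $A_i\cdot M_i=1$;
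- **(ii)** $\delta=0$ and the curves are smooth.

Let $\mathcal C_i\subset X\times\mathbb P^\delta$ be the universal curves. We take $B=(\mathbb P^\delta)^N$ and $\mathcal M_i=\mathcal O(\mathcal C_i)$. In case (ii), let $A_i$ be the line bundle of a point on the $i$-th curve.

**Lemma 3.** *Proposition 1 holds for test families. In case (ii), $G|_{s=0}$ is a unit of $R$.*

*Proof.* **Step 1: compactified Jacobians.** Let $p_i$ be the arithmetic genus of $M_i$. Let $\mathcal J_i\to\mathbb P^\delta$ be the relative compactified Jacobian, parametrizing torsion-free rank one sheaves with $\chi=0$ on the curves. It is projective [AK].

By [AIK], the relative Hilbert scheme $\mathcal C_i^{[m]}$ has dimension $m+\delta$, and $\mathcal J_i$ is a local complete intersection of pure dimension $p_i+\delta$. Since $A_i$ has degree one on the curves, there is a universal sheaf $\mathcal F_i$ on $X\times\mathcal J_i$ [HL, §4.6]. Put $\mathcal F_i(d)=\mathcal F_i\otimes A_i^{-d}$. It has $\chi=-d$, and its Chern character is polynomial in $d$.

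The tautological section of $\mathcal M_i^{[m_i]}$ cuts out $\mathcal C_i^{[m_i]}\subset X^{[m_i]}\times\mathbb P^\delta$ in the expected dimension. Therefore
$$c_{m_i}(V_i)=(-1)^{m_i}[\mathcal C_i^{[m_i]}].$$
On this locus, $F_i$ is the class of the subsheaf
$$I_{Z_i/\mathcal C_i}\otimes E_i'(\mathcal C_i)\subset E_i'(\mathcal C_i)|_{\mathcal C_i}.$$

For a torsion-free rank one sheaf $\mathcal F$ on an integral curve $C\subset X$, duality gives
$$\operatorname{Hom}_C(\mathcal F,E_i'(C)|_C)=\operatorname{Ext}^1_X(\mathcal F,E_i'),$$
and every nonzero such homomorphism is injective. Forget the torus weight for a moment, and represent $R\mathcal Hom_\pi(\mathcal F_i(d_i),E_i')[1]$ by a complex of vector bundles $U^0\to U^1$ on $\mathcal J_i$. Then $\mathcal C_i^{[m_i]}$ is the zero scheme of $\mathcal O(-1)\to U^1$ on the bundle of lines $\mathbb P(U^0)$. This is the Abel map of [AK]. The complex has rank $m_i+1-p_i$, so this zero scheme also has the expected dimension.

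Put $\zeta_i=c_1(\mathcal O(1))$ and $z_i=w_i-\zeta_i$, so that $F_i=\mathcal F_i(d_i)e^{z_i}$. Put $U_i=-\langle F_i,E_i'\rangle$. The projective bundle formula shows that pushforward from $\mathcal C_i^{[m_i]}$ to $\mathcal J_i$ is
$$P(\zeta_i)\longmapsto\operatorname*{Res}_{\zeta_i=0}\frac{P(\zeta_i)}{\mathsf e(U_i)}\,d\zeta_i ,\tag{5}$$
where $\zeta_i$ on the right is a formal variable. This holds for every $d_i\in\mathbb Z$. If $m_i<0$, the zero scheme is empty and the residue vanishes.

**Step 2: a symmetric integrand.** Substituting $S_i=E_i'+F_i$ gives
$$T_{ij}=\langle E_i',E_j-E_j'\rangle+\langle F_i,E_j-E_j'\rangle-\langle E_i',F_j\rangle-\langle F_i,F_j\rangle .$$
The first term is trivial of rank $K\cdot(L_j-L_i)$, with weight $w_j-w_i$. For $i=j$, Serre duality gives
$$T_{ii}+\langle F_i,F_i\rangle=\langle E_i',F_i\rangle^\vee-\langle E_i',F_i\rangle+U_i .$$
The rank of $\langle E_i',F_i\rangle$ is $M_i\cdot(M_i-K)/2-m_i$. Since $\mathsf e(V^\vee)=(-1)^{\operatorname{rk}V}\mathsf e(V)$, we obtain
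$$(-1)^{m_i}\frac{g(T_{ii})}{\mathsf e(U_i)}=\varepsilon_i\,\varphi\big(T_{ii}+\langle F_i,F_i\rangle\big)\,g\big(-\langle F_i,F_i\rangle\big),\qquad\varepsilon_i=(-1)^{M_i\cdot(M_i-K)/2}.$$

The diagonal and off-diagonal factors now combine to give
$$G=C\prod_i\varepsilon_i\sum_{d\in\mathbb Z^N}\mathbf q^d\operatorname*{Res}_{\zeta=0}\operatorname{pr}_*\Big[\tau(-F)\,\varphi\Big(\langle F,E-E'\rangle-\langle E',F\rangle-\sum_{i\ne j}\langle F_i,F_j\rangle\Big)\prod_ig\big(-\langle F_i,F_i\rangle\big)\Big]d\zeta.\tag{6}$$
Here $\operatorname{pr}:\prod_i\mathcal J_i\to B$, and
$$C=\tau(E-E')\prod_{i<j}\left(\frac{\varphi(w_j-w_i)}{\varphi(w_i-w_j)}\right)^{K\cdot(L_j-L_i)}\in\Bbbk[[w,s]]^\times .$$

**Step 3: summation.** Expand (6) using (2). Among the ranks that occur as exponents, only two kinds depend on $d_i$:

- $-\langle E_k',F_i\rangle$ has rank $d_i+\text{const}$ and weight $z_i-w_k$.
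- $-R\pi_*(\alpha\otimes F_i)$ has rank $rd_i+\text{const}$ and weight $z_i$.

All Chern characters are polynomial in $d$, and the spaces $\mathcal J_i$ do not depend on $d$. So the expression under the residue, including $C\prod\varepsilon_i$, has the form
$$\prod_ib(z_i)^{d_i}\sum_{k_1,\dots,k_N\geq0}d_1^{k_1}\cdots d_N^{k_N}\,\Psi_{k_1\dots k_N},\qquad\Psi_{k_1\dots k_N}\in H^*(B)\otimes R[[s]].$$
The sum is finite for each coefficient in $s$.

For a Laurent series $\Psi$ at $z_i=w_i$, use $1/b(z_i)$ as the local coordinate in the residue. This gives the Lagrange formula
$$\sum_{d_i\in\mathbb Z}q_i^{d_i}\operatorname*{Res}_{\zeta_i=0}b(z_i)^{d_i}\Psi(z_i)\,d\zeta_i=\frac{\Psi(z_i)}{\eta(z_i)},$$
where on the right $q_i=1/b(z_i)$. A factor $d_i$ acts as $q_i\partial_{q_i}=-\eta(z_i)^{-1}\partial_{z_i}$. Therefore
$$G=\sum_{k_1,\dots,k_N}\ \prod_i\Big(-\frac1{\eta(z_i)}\frac{\partial}{\partial z_i}\Big)^{k_i}\ \frac{\Psi_{k_1\dots k_N}}{\eta(z_1)\cdots\eta(z_N)}.\tag{7}$$

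This lies in $H^*(B)\otimes R[[s]]$. In the bracket of (6), the $w_k$ and $L_k$ occur only through the total classes $E$ and $E'$, and the $F_i$ occur symmetrically. The constant $C$ does not depend on the curves. The location $z_i=w_i$ of the residue no longer appears in (7). Hence (7) is covariant.

**Step 4: smooth curves.** In case (ii), normalize the Poincaré bundle at a point, and let $\theta_i$ be the theta class. For $A\in K^0(X)$, Grothendieck–Riemann–Roch gives
$$\operatorname{ch}R\pi_*\big(A\otimes\mathcal F_i(d)\big)=c_1(A)\cdot M_i-\operatorname{rk}(A)(d+\theta_i),\qquad\operatorname{ch}\langle\mathcal F_i(d),\mathcal F_j(d')\rangle=-M_i\cdot M_j.$$
At $s=0$, the class $\theta_i$ therefore enters (6) only through $\exp(\eta(z_i)\theta_i)$, whose integral is $\eta(z_i)^{p_i}$. Thus
$$\begin{aligned}G|_{s=0}=C|_{s=0}&\prod_i\varepsilon_i\,g(0)^{M_i^2}\,\eta(z_i)^{p_i-1}f(z_i)^{-c_1(\alpha)\cdot M_i}\prod_{i\ne j}\varphi(z_i-z_j)^{M_i\cdot M_j}\\ \times&\prod_{i,k}\varphi(w_k-z_i)^{-K\cdot M_i}\,\varphi(z_i-w_k)^{(L_k-K)\cdot M_i}.\end{aligned}\tag{8}$$
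This is a unit of $R$. ∎

As a check, put $M_i=K$, $L_k=\mathcal O$, $f=1$ and $w=0$ in (8), and multiply by $q^\nu=q^{-NK^2}$. The identities of Section 2 then give exactly Lim's formula for $\beta=0$ [L, Theorem 3].

## 6. From test families to arbitrary families

Let $X$, $B$ and the $\mathcal M_i$ be arbitrary, still with all $W_i$ empty. Write the Künneth decomposition
$$c_1(\mathcal M_i)=M_i+\xi_i+h_i\in H^2(X)\oplus\big(H^1(X)\otimes H^1(B)\big)\oplus H^2(B).$$
Let $G_0$ be the $H^0(B)$-component of $G|_{s=0}$.

### The factor $G_0$ is a covariant unit of $R$

Let $H$ be very ample, and let $G_0(k)$ be obtained by replacing every $M_i$ with $M_i+kH$. For $k\gg0$, Bertini's theorem and Lemma 3 show that $G_0(k)$ is a covariant unit of $R$.

The exponents in $\kappa$ are polynomials in $k$ of degree at most two. By Lemma 2, so is $\log(G_0(k)/\kappa)$. Taking third differences,
$$G_0(k)=G_0(k+1)^3\,G_0(k+2)^{-3}\,G_0(k+3).$$
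Descending induction on $k$ proves the claim for $G_0=G_0(0)$.

### The remaining factor

Expand $\mathfrak F$ in a Taylor series about the point where $c_1(\mathcal M_i)=h_i$ and all other classes in $\gamma$ vanish. This gives
$$\log(G/G_0)=\sum_\mu\mathfrak F_\mu(h,s)\,\pi_*\mu.\tag{9}$$
Here $\mu$ runs over the finitely many formal monomials of real degree four along $X$ in the $M_i$, the $\xi_i$ and the other classes in $\gamma$. The universal series $\mathfrak F_\mu\in\mathbb K[[\mathbf q]][[h,s]]$ is the corresponding Taylor coefficient. When $\mu$ contains no $\xi_i$, we have subtracted its value at $h=s=0$.

It suffices to show that every $\mathfrak F_\mu$ lies in $R[[h,s]]$, and that the formal sum $\sum_\mu\mathfrak F_\mu\,\mu$ is covariant.

**Monomials containing no $\xi_i$.** Fix $\delta$. We claim that the vectors $(\int_X\mu)_\mu$ of test families of type (i) satisfy no nontrivial linear relation.

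Take $X$ to be $\mathbb P^1\times\mathbb P^1$ or its blowup at a point. If $M$ is $(2\delta+1)$-very ample, a general $\delta$-dimensional subsystem of $|M|$ consists of integral curves [KT, Proposition 5.1]. If $M$ is primitive, unimodularity gives a line bundle $A$ with $A\cdot M=1$. The Picard rank is at least two, so classes with both properties are Zariski dense in $H^2(X,\mathbb C)$.

The $L_i$ are arbitrary, and so are $\alpha$ and the $\alpha_a$ apart from their ranks. A linear relation is therefore a polynomial identity in all these classes. Restrict each variable divisor class to the multiples of an ample class $H$. Since $H^2\ne0$ and $K\cdot H\ne0$, all coefficients of the relation vanish, except possibly those of $c_1(X)^2$ and $c_2(X)$. These vanish too, because the two surfaces have Chern numbers $(8,4)$ and $(7,5)$. This proves the claim.

For a test family, $\xi_i=0$ and $H^*(B)=\Bbbk[h]/(h_1^{\delta+1},\dots,h_N^{\delta+1})$. By Lemma 3 and the result on $G_0$, the left side of (9) has coefficients in $R$ and is covariant. By the claim, we can solve (9) for each $\mathfrak F_\mu$ modulo the $h_i^{\delta+1}$, and we can compare coefficients of $\mu$ in the covariance identity. Letting $\delta\to\infty$ proves both assertions for these monomials.

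**Monomials containing some $\xi_i$.** Such a monomial has two or four $\xi$-factors. The variables $M_i,\xi_i,h_i$ enter $\mathfrak F$ only through their sum. So if $\mu'$ is obtained from $\mu$ by replacing a factor $\xi_i\xi_j$ with $M_i$, then
$$\mu!\,\mathfrak F_\mu=\partial_{h_j}\big(\mu'!\,\mathfrak F_{\mu'}\big),$$
where $\mu!$ is the product of the factorials of the exponents. Both assertions follow from the previous case.

This proves Proposition 1 when $E$ is a sum of line bundles. ∎

## 7. Arbitrary torsion-free sheaves

We show that each point of $W_i$ multiplies $G$ by a covariant element of $R[[h,s]]$. In Lemmas 4 and 5, all $W_i$ are still empty.

Fix a point $o\in X$. Restrictions to $o$ are derived. For a polynomial $O$ in the classes $\operatorname{ch}_k(\mathcal I_j|_o)$, let $G[O]$ be defined like $G$, with $\Omega_m$ replaced by $O\,\Omega_m$.

**Lemma 4.** *There is a universal ring homomorphism $\rho$, with values in $\mathbb K[[\mathbf q,h,s]]$, such that $G[O]=\rho(O)\,G$. Moreover, for every $\psi$,*
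$$\rho\big(\psi[F|_o]\big)=\sum_{j=1}^N\sum_{k\ge1}\lambda_{jk}\,\psi^{(k)}(z_j).\tag{10}$$
*The $\lambda_{jk}\in R[[h,s]]$ are independent of $\psi$, vanish at $h=0$, and tend to zero $(h,s)$-adically as $k\to\infty$. The right side of (10) is covariant.*

We extend $\rho$ linearly, and to power series by continuity. This is possible because a class of degree $k$ vanishes unless $2\sum m_i\ge k$. In (10), $\psi$ may be any collection of Taylor series at $w_1,\dots,w_N$ with coefficients in a $\mathbb K$-algebra.

*Proof.* Repeat Lemma 2 with the extra insertion
$$\exp\pi_*\sum_{j,\,k\geq1}\omega_{jk}\operatorname{ch}_k\mathcal I_j,$$
for finitely many arbitrary classes $\omega_{jk}\in H^4(X)$, which we add to the list $\gamma$. The product of $\omega_{jk}$ with any class of positive degree along $X$ is zero. So $\log(G/\kappa)$ changes by $\sum\rho_{jk}\int_X\omega_{jk}$, for universal $\rho_{jk}\in\mathbb K[[\mathbf q,h,s]]$. Exponentiating and comparing coefficients of the numbers $\int_X\omega_{jk}$ proves the first statement.

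For a test family of type (i), inserting $\psi[F|_o]$ multiplies the bracket in (6) by
$$\sum_{j}\sum_{k\ge1}\psi^{(k)}(z_j)\operatorname{ch}_k\big(\mathcal F_j(d_j)|_o\big).$$
Apply (7) and divide by $G$, which is a covariant unit of $H^*(B)\otimes R[[s]]$. This gives (10) modulo the $h_i^{\delta+1}$, as a covariant sum that is finite for each coefficient in $s$.

The functionals $\psi\mapsto\psi^{(k)}(z_j)$ are linearly independent, so the coefficients are compatible as $\delta$ grows. For $\delta=0$ we can choose $o$ off the curves, so the coefficients vanish at $h=0$. ∎

Write $P_u=\mathcal O_oe^u$. Treat the $h_j$ as formal variables, by taking $B=(\mathbb P^\delta)^N$ and letting $\delta\to\infty$. After inverting $h_i$, we can define
$$\Theta_i=q_i^{-1}\,\tau(-P_{w_i})\,\varphi\big(-\langle S,P_{w_i}\rangle\big).$$

**Lemma 5.** *We have*
$$\rho(\Theta_i)=\exp\sum_{j,k}\lambda_{jk}\,(\log\varphi)^{(k)}(z_j-w_i).$$
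*In particular, $\rho(\Theta_i)$ is a covariant element of $R[[h,s]]$.*

*Proof.* **Step 1: a Hecke correspondence.** This step is in the spirit of [Ne]. Put $u=w_i+v$ and
$$Y(v)=\mathsf e\big(\langle S_i,P_u\rangle\big)=\sum_{k\ge0}(-1)^kc_k(\mathcal I_i|_o)\,(v-h_i)^{1-k}.$$
Negative powers of $v-h_i$ are expanded in powers of $h_i/v$.

Let $\Gamma\subset X^{[m_i-1,m_i]}$ be the locus of pairs $Z'\subset Z$ that differ at $o$. It has pure dimension $2m_i-2$. Let $\pi_-$ and $\pi_+$ be its maps to $X^{[m_i-1]}$ and $X^{[m_i]}$, and put $\hat v=h_i+c_1(\mathcal L)$.

Via $\pi_-$, the scheme $\Gamma$ parametrizes one-dimensional quotients of the fibre of $I_{Z'}$ at $o$. Via $\pi_+$, it parametrizes lines in the socle $\operatorname{Tor}_1(I_Z,\mathcal O_o)$; see [ES, EGL]. Using two-term locally free resolutions of the universal ideals, both descriptions present $\Gamma$ as a zero scheme of expected dimension in a projective bundle. As in (5), for $k\geq0$,
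$$\pi_{+*}(\hat v^k)=\operatorname*{Res}_{v=0}v^k\,Y\,dv,\qquad\pi_{-*}(\hat v^k)=\operatorname*{Res}_{v=0}v^k\,Y^{-1}\,dv.\tag{11}$$

Passing from $Z'$ to $Z$ subtracts $P_{w_i+\hat v}$ from $S_i$ and adds it to $Q_i$. It adds to $V_i$ a line with first Chern class $-\hat v$. Since $\langle P_u,P_u\rangle=0$, we get
$$\pi_+^*\Omega=\pi_-^*\big(\Omega\cdot\Xi(v)\big)\big|_{v=\hat v},$$
where $\Xi$ is the power series
$$\begin{aligned}\Xi(v)&=-v\,\tau(P_u)\,g\big(\langle S_i,P_u\rangle-\langle P_u,Q_i\rangle\big)\prod_{j\ne i}\varphi\big(\langle S_j,P_u\rangle-\langle P_u,Q_j\rangle\big)\\&=-Y^2\,\tau(P_u)\,\varphi\big(\langle S,P_u\rangle-\langle P_u,Q\rangle\big).\end{aligned}$$
The second equality uses $\mathsf e(\langle P_u,Q_i\rangle)=v/Y$.

Integrate $\hat v^k\pi_+^*\Omega$ using each of the two formulas in (11), and sum over $m$. The results agree for every $k\geq0$. Hence
$$\rho(Y)-q_i\,\rho(\Xi/Y)$$
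contains no negative powers of $v$. Divide it by $\tau(P_u)\,\rho\big(Y\varphi(\langle S,P_u\rangle)\big)$, which is an invertible power series in $v$. We conclude that
$$\mathcal T(v):=\tau(-P_u)\,\rho\big(\varphi(-\langle S,P_u\rangle)\big)+q_i\,\rho\big(\varphi(-\langle P_u,Q\rangle)\big)\tag{12}$$
lies in $\mathbb K[[\mathbf q,h,s,v]]$. We evaluate $\mathcal T(0)$ in two ways.

**Step 2: expansion in $\mathbf q$ and $s$.** In each summand of (12), the coefficient of a monomial in $\mathbf q,s$ lies in $\mathbb K[[v,h]][(v-h_i)^{-1}]$. We may therefore set $v=0$ in each summand, after inverting $h_i$. The second summand is $\rho(v/Y)$ times a power series, so it vanishes. Hence
$$\mathcal T(0)=q_i\,\rho(\Theta_i).$$

**Step 3: expansion in $h$ and $s$.** We have $S|_o=\sum_ke^{w_k}+F|_o$ and $Q|_o=-F|_o$. By Lemma 4,
$$\mathcal T(v)=\frac{\tau(-P_u)}{\prod_k\varphi(u-w_k)}\exp\Big(-\sum_{j,k}\lambda_{jk}\,\partial_{z_j}^k\log\varphi(u-z_j)\Big)+q_i\exp\Big(\sum_{j,k}\lambda_{jk}\,\partial_{z_j}^k\log\varphi(z_j-u)\Big).$$
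In each summand, the coefficient of a monomial in $h,s$ lies in
$$\mathbb K[[\mathbf q,v]]\big[(q_1\cdots q_N)^{-1},\ (v-(z_i-w_i))^{-1}\big].$$
Since $z_i-w_i$ is invertible in $\mathbb L$, we may again set $v=0$ in each summand. This time the first summand vanishes, because of the factor $1/\varphi(v)$. Comparing with Step 2 proves the lemma. ∎

**End of the proof of Proposition 1.** Let the $W_i$ be arbitrary. Let $G^\circ$ be the series defined with the same $L_i$ and $\mathcal M_i$, but with all $W_i$ empty. At the level of Chern characters,
$$E_i=L_ie^{w_i}-l_iP_{w_i}.$$

Twist each $\mathcal M_i$ by an auxiliary invertible weight $x_i$, so that $h_i$ becomes $h_i+x_i$. Replace $c_{m_i+l_i}(V_i)$ by $\mathsf e_{m_i,l_i}:=\mathsf e(V_ie^{-x_i})$. Call the resulting series $G(x)$ and $G^\circ(x)$.

Increasing $l_i$ by one has the following effects:

- it adds $\langle S_i,P_{w_i}\rangle$ to $V_i$;
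- it subtracts $\langle S_j,P_{w_i}\rangle$ from $T_{ji}$, for every $j$;
- it subtracts $P_{w_i}$ from $Q$;
- it lowers $d_i$ by one.

Together these multiply the summand of $G(x)$ by $\Theta_i$. By Lemma 4,
$$G(x)=G^\circ(x)\prod_i\rho(\Theta_i)^{l_i}\big|_{h\mapsto h+x}.\tag{13}$$

To set $x=0$, we need $\mathsf e_{m,l}$ to be polynomial in $x_i$. Its constant term is then $c_{m+l}(V_i)$. This is a case of Carlsson–Okounkov vanishing [CO], and it also follows directly from (11). Indeed, $c_1(\mathcal I_i|_o)=0$, so (11) gives
$$Y(v)=v-h_i-x_i+\pi_{+*}(v-\hat v)^{-1}.$$
Also $\pi_+^*\mathsf e_{m,l}=-\hat v\,\pi_-^*\mathsf e_{m-1,l}$. Therefore
$$\mathsf e_{m,l+1}=Y(0)\,\mathsf e_{m,l}=-(h_i+x_i)\,\mathsf e_{m,l}+\pi_{+*}\pi_-^*\mathsf e_{m-1,l},$$
where the last term is absent for $m=0$. Polynomiality follows by induction on $l$, since $V_i$ is a vector bundle when $l=0$.

Setting $x=0$ in (13) gives $G=G^\circ\prod_i\rho(\Theta_i)^{l_i}$. By Section 6 and Lemma 5, every factor lies in $H^*(B)\otimes R[[s]]$ and is covariant. This proves Proposition 1, and hence Theorems A and B and Corollary C. ∎

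## 8. Stable pairs

Let $\mathrm{Pair}_n$ be the moduli space of maps $\mathcal O_X^N\to Q$ with zero-dimensional cokernel, where $Q$ is pure of dimension one, $c_1(Q)=\beta$ and $\chi(Q)=n$. It has a virtual class with $T^{\rm vir}=\langle\mathcal O^N-Q,Q\rangle$ [Lin].

**Theorem D.** *Theorems A and B and Corollary C hold with $\mathrm{Pair}_n$ in place of $\mathrm{Quot}_n$.*

*Proof.* The torus-fixed loci are products of rank one pair spaces. These are the nested Hilbert schemes $X^{[0,m_i]}_{\beta_i}$, with the same virtual classes [GSY, Proposition 3.1]. By [GT, Theorem 5], formula (4) holds with the definitions
$$\mathcal M_i=\mathcal O(D_i),\quad S_i=(\mathcal I_i\otimes\mathcal M_i)^\vee e^{w_i},\quad V_i=\mathcal M_i^{[m_i]},\quad d_i=\chi(Q_i),\quad\nu=0.$$
The proof of Lemma 2 is unchanged.

In a test family, $c_{m_i}(V_i)=[\mathcal C_i^{[m_i]}]$. This scheme parametrizes torsion-free rank one sheaves on the curves together with a nonzero section up to scale [PT, Appendix B]. So (5) holds with
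$$Q_i=\mathcal F_i(-d_i)e^{z_i},\qquad z_i=w_i+\zeta_i,\qquad U_i=\langle E_i,Q_i\rangle .$$
Since $T_{ii}=U_i-\langle Q_i,Q_i\rangle$, formula (6) holds with $C=\varepsilon_i=1$ and with bracket
$$\tau(Q)\,\varphi\Big(\langle E,Q\rangle-\sum_{i\ne j}\langle Q_i,Q_j\rangle\Big)\prod_ig\big(-\langle Q_i,Q_i\rangle\big).$$

This is symmetric in the $Q_i$. Each of its coefficients in $s$ is $\prod_i b(z_i)^{d_i}$ times a polynomial in $d$. Hence (7) holds, up to the sign $(-1)^N$. For smooth curves at $s=0$, the theta classes enter through $\exp(-\eta(z_i)\theta_i)$, so $G|_{s=0}$ is again a unit of $R$.

This establishes Lemma 3 for pairs. Section 6 uses only Lemmas 2 and 3, and the deductions in Sections 2 and 3 apply unchanged. ∎
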